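\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Ag}{\mathrm{Ag}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\title{NP-Hardness of Coloring $2$-Colorable $3$-Uniform Hypergraphs with $\log^{\Omega(1)} N$ Colors, and Almost-Polynomial Hardness for Uniformity Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
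We prove that, for every $\eps>0$, it is NP-hard to color a $2$-colorable $3$-uniform hypergraph on $N$ vertices with $(\log N)^{1/2-\eps}$ colors. Under $\mathrm{P}\neq\mathrm{NP}$, only a constant number of colors had been ruled out, by Dinur, Regev, and Smyth [Combinatorica'2005]. This answers a question of Bhangale, Krishna Priya KM, and Rubin-Toles, who proved quasi-NP-hardness for $(\log N)^{1/8}$ colors. We also prove that it is quasi-NP-hard to color a $2$-colorable $4$-uniform hypergraph with $2^{(\log N)^{\Omega(1)}}$ colors. The previous bound for uniformity four was below $\log N$, and almost-polynomial hardness required uniformity eight.
\end{abstract}

\section{Introduction}

A hypergraph is \emph{$k$-uniform} if all of its edges have $k$ vertices. A set of vertices is \emph{independent} if it contains no edge, and a $\chi$-coloring is a partition of the vertices into $\chi$ independent sets. We ask how many colors an efficient algorithm needs on an $N$-vertex hypergraph that is promised to be $2$-colorable. Two colors suffice when $k=2$, and hardness for one value of $k$ carries over to larger values, so $k=3$ is the central case. A problem is \emph{quasi-NP-hard} if 3SAT reduces to it in deterministic time $2^{(\log n)^{O(1)}}$.

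For $k=3$, Krivelevich, Nathaniel, and Sudakov~\cite{KNS01} gave a polynomial-time algorithm using $\tilde O(N^{1/5})$ colors. Dinur, Regev, and Smyth~\cite{DRS05} proved NP-hardness for every constant number of colors and quasi-NP-hardness for $\Omega((\log\log N)^{1/3})$ colors. Wrochna~\cite{Wro22} later simplified their proof. Recently, Bhangale, Krishna Priya KM, and Rubin-Toles~\cite{BKR26} raised the quasi-NP-hardness to $\Omega((\log N)^{1/8})$ colors, and to $\Omega((\log N)^{1/4})$ colors under randomized quasi-polynomial reductions. They asked whether the constant bound under $\mathrm{P}\neq\mathrm{NP}$ can be improved. All of these proofs use a multilayered PCP~\cite{DGKR05}, whose size is superpolynomial once the number of colors grows. The recent NP-hardness results for coloring $3$-colorable graphs~\cite{FMW26,Ope26} are also stated for a constant number of colors.

More is known for larger $k$. For $k=4$, the work of Guruswami, H{\aa}stad, and Sudan~\cite{GHS02} was improved by Saket~\cite{Sak14} and Bhangale~\cite{Bha18}. The latter proved NP-hardness for $(\log N)^{\Omega(1)}$ colors and quasi-NP-hardness for $\Omega(\log N/\log\log N)$ colors. Guruswami et al.~\cite{GHH14} passed the polylogarithmic range for $k=8$. Khot and Saket~\cite{KS14} reached $2^{(\log N)^{\Omega(1)}}$ colors for $k=12$, Varma~\cite{Var15} lowered the uniformity to $8$, and Huang~\cite{Hua15} obtained the exponent $1/10-o(1)$.

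Our main result answers the question of~\cite{BKR26}. It gives more colors than either of their theorems, under the weakest possible assumption.

\begin{theorem}\label{thm:main}
Fix $\eps>0$ and $k\ge3$. Given a $k$-uniform hypergraph on $N$ vertices, it is NP-hard to distinguish the case that it is $2$-colorable from the case that its chromatic number exceeds $(\log N)^{1/2-\eps}$.
\end{theorem}

With a smaller exponent, the reduction has almost-linear size. Hence, under the Exponential Time Hypothesis (ETH), exhaustive search is nearly optimal.

\begin{theorem}\label{thm:eth}
Assume ETH. There is a constant $c>0$ such that, for every $\delta>0$, no algorithm running in time $2^{N^{1-\delta}}$ colors every $2$-colorable $3$-uniform hypergraph on $N$ vertices with $(\log N)^c$ colors.
\end{theorem}

A second reduction shows that one more vertex per edge is enough for almost-polynomial hardness, even of finding a single large independent set.

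\begin{theorem}\label{thm:four}
There is a constant $c>0$ such that, given a $4$-uniform hypergraph on $N$ vertices, it is quasi-NP-hard to distinguish the case that it is $2$-colorable from the case that it has no independent set of size $N/2^{(\log N)^c}$.
\end{theorem}

In particular, it is quasi-NP-hard to color a $2$-colorable $4$-uniform hypergraph with $2^{(\log N)^c}$ colors. This is an exponential improvement over~\cite{Sak14,Bha18}.

\subsection{Techniques}

In~\cite{DRS05}, each Label Cover variable is replaced by a block of subsets of its alphabet. A hyperedge consists of two disjoint sets in the block of a variable $x$, together with a set in the block of a variable $y$ that contains the projection of the labels they leave uncovered. A coloring can use separate palettes for $x$ and $y$. This is why that reduction needs at least $\chi$ layers, and size $n^{\Omega(\chi)}$, to rule out $\chi$ colors.

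We use no layers. We attach blocks to the \emph{constraints} of an ordinary Label Cover instance, so that all blocks are of one kind. The block of a constraint between $x$ and $y$ consists of subsets of the alphabet of $x$, and it plays two roles. It contains two disjoint sets of the same color that leave only a short list of labels uncovered, and this list is used to label $x$. It also contains sets that include entire fibers of the projection, and these serve as third vertices on behalf of $y$. Lemma~\ref{lem:main} shows that a single color can play both roles. Hyperedges run along paths of three constraints, and the most popular color yields a labeling of value $1/(8\chi^5)$. This is within reach of polynomial-size PCPs~\cite{MR10,DS14}.

The proof of Lemma~\ref{lem:main} applies the Borsuk--Ulam theorem to sign patterns of polynomials, as in the classical treatment of Schrijver graphs~\cite{Sch78,Mat03}. Such graphs were used to keep blocks small in~\cite{Bha18,BKR26}. The idea of excluding a color by inserting a forbidden set into every vertex appears in~\cite{Wro22}, with lists of exponential size. We exclude all unsuitable colors at once and keep the lists polynomial in $\chi$.

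Earlier super-polylogarithmic bounds replace the Long Code by shorter algebraic codes. For Theorem~\ref{thm:four} we keep the Long Code, over an alphabet of polylogarithmic size. The difficulty is that an independent set may occupy a super-polylogarithmically small fraction of the blocks, while Label Cover over such an alphabet has only inverse-polylogarithmic soundness. We build an outer verifier with few labels and an exponentially small tail bound (Lemma~\ref{lem:tail}). Its queries are the points of a line, arranged as in Chan's direct sum construction~\cite{Cha16}. Circle-valued tables and Lipschitz functions for the sup metric are also used in~\cite{Ope26}, there with a junta theorem and a multilayered PCP. We instead use Stein's method under a tilted measure, which loses only polynomial factors. The four-query test on top is of the type used in~\cite{GHS02}.

We do not obtain super-polylogarithmic hardness for $2$-colorable $3$-uniform hypergraphs, and we leave this open. The constant $c$ in Theorem~\ref{thm:four} is not optimized and is much smaller than Huang's exponent for uniformity eight.

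\section{Preliminaries}

\subsection{Label Cover}

\begin{definition}
A Label Cover instance $\Phi$ has variable sets $X,Y$, alphabets $R,R'$, and a list $E$ of constraints. Each $e\in E$ has endpoints $x_e\in X$ and $y_e\in Y$ and a map $\phi_e:R\to R'$. A labeling $A$ assigns elements of $R$ to $X$ and elements of $R'$ to $Y$. It satisfies $e$ if $\phi_e(A(x_e))=A(y_e)$. The value $\val(\Phi)$ is the largest fraction of constraints satisfied by a labeling.
\end{definition}

The $r$-fold parallel repetition $\Phi^{\otimes r}$ has $r$-tuples of variables, labels, and constraints. It has value $1$ if $\Phi$ does.

\begin{theorem}[\cite{DS14}]\label{thm:ds}
If $\val(\Phi)\le\gamma$, then $\val(\Phi^{\otimes r})\le(4\gamma)^{r/4}$ for every $r\ge1$.
\end{theorem}

A reduction from 3SAT has \emph{soundness $\gamma$} if it maps satisfiable formulas to instances of value $1$ and unsatisfiable formulas to instances of value at most $\gamma$. Below, $n$ is the size of the formula. Both reductions are deterministic and run in time polynomial in their output.

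\begin{theorem}[\cite{MR10}]\label{thm:mr}
There is a constant $C_0\ge1$ such that, for every fixed $0<\alpha<1/C_0$, 3SAT reduces to Label Cover with soundness $(\log n)^{-\alpha}$, with $n^{1+o(1)}$ constraints and alphabets of size at most $2^{(\log n)^{C_0\alpha}}$.
\end{theorem}

\begin{theorem}[\cite{ALM98,AS98,Raz98}]\label{thm:raz}
For every $0<\gamma\le1/2$, which may depend on $n$, 3SAT reduces to Label Cover with soundness $\gamma$, with $n^{O(\log(1/\gamma))}$ constraints and alphabets of size $\gamma^{-O(1)}$.
\end{theorem}

\subsection{Standard Lemmas}

Our constructions may produce edges with repeated vertices, which are then smaller than intended. The first lemma restores uniformity.

\begin{lemma}\label{lem:copies}
Let $\cH_0$ be a hypergraph on $V$ whose edges have size at most $k$. Let $\cH$ be the $k$-uniform hypergraph on $V\times[b]$ whose edges are the $k$-sets whose projection to $V$ contains an edge of $\cH_0$.
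\begin{enumerate}
\item If $\cH_0$ is $2$-colorable, then so is $\cH$.
\item If $b\ge k\chi$ and $\cH$ is $\chi$-colorable, then so is $\cH_0$.
\item If $\cH$ has an independent set of density at least $\delta+k/b$, then $\cH_0$ has one of density at least $\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, give each copy the color of its original. If $W$ is independent in $\cH$, then the vertices of $V$ with at least $k$ copies in $W$ are independent in $\cH_0$. The other two items follow by counting.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $\mathcal A,\mathcal B$ be subsets of a product of $m$ finite probability spaces, each of measure at least $\ee^{-\ell}$. Then some element of $\mathcal A$ and some element of $\mathcal B$ differ in at most $\sqrt{2m\ell}$ coordinates.
\end{lemma}
\begin{proof}
Let $D$ be the Hamming distance to $\mathcal A$. By McDiarmid's inequality~\cite{McD89}, each of the events $D\le\E D-s$ and $D\ge\E D+s$ has probability at most $\exp(-2s^2/m)$. Hence $\E D\le\sqrt{m\ell/2}$ and $\min_{\mathcal B}D\le\E D+\sqrt{m\ell/2}$.
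\end{proof}

We write $\Ent$ for Shannon entropy in bits. The next lemma is a form of Shearer's inequality.

\begin{lemma}\label{lem:shearer}
Let $S$ and $U$ be independent random subsets of a finite set $\Omega$, with $\Pr[\omega\in U]\le\eta$ for all $\omega$. Then
$\E_U\bigl[|U|-\Ent(S\cap U)\bigr]\le\eta\,(|\Omega|-\Ent(S))$,
where the entropy on the left is taken with $U$ fixed.
\end{lemma}
\begin{proof}
Order $\Omega$, and let $\delta_\omega\ge0$ be one minus the entropy of the bit $\mathbf 1[\omega\in S]$ given all earlier bits. By the chain rule, $\sum_\omega\delta_\omega=|\Omega|-\Ent(S)$ and $|U|-\Ent(S\cap U)\le\sum_{\omega\in U}\delta_\omega$.
\end{proof}

\subsection{Interval Families}

Fix an integer $\chi\ge2$ and a map $\phi:R\to R'$. Identify $R$ with $\{1,\dots,|R|\}$ in such a way that every fiber of $\phi$ is an interval.

\begin{definition}
The family $\cI(\phi)$ consists of all subsets of $R$ that are unions of at most $10\chi^2$ intervals.
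\end{definition}

Listing endpoints shows that $|\cI(\phi)|\le(|R|+1)^{20\chi^2}$. We use the following form of the Borsuk--Ulam theorem~\cite{Mat03}: if the unit sphere of $\mathbb R^\chi$ is covered by at most $\chi$ open sets, then one of them contains two antipodal points.

\begin{lemma}\label{lem:main}
For every assignment of colors from $[\chi]$ to the members of $\cI(\phi)$, there are a color $c$ and sets $B\subseteq R$ and $L\subseteq R'$, with $|B|\le2\chi$ and $|L|\le4\chi^3$, such that the following hold.
\begin{enumerate}
\item There are disjoint $S_1,S_2\in\cI(\phi)$, both of color $c$, with $R\setminus(S_1\cup S_2)=B$.
\item For every $T\subseteq R'\setminus L$ with $|T|\le2\chi$, some $S\in\cI(\phi)$ of color $c$ contains $\phi^{-1}(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a color \emph{good} if it satisfies the second property for some $L$ of size at most $4\chi^3$, and \emph{bad} otherwise. We must find a good color with the first property.

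For every bad color $c$ and every $j\in[\chi]$, choose two sets $T^+_{c,j},T^-_{c,j}\subseteq R'$ of size at most $2\chi$ such that no set of color $c$ contains $\phi^{-1}(T^+_{c,j})$ and none contains $\phi^{-1}(T^-_{c,j})$. We can make all these sets pairwise disjoint by choosing them one at a time. Indeed, the union of the sets already chosen has size at most $2\chi^2\cdot2\chi$, and we apply the definition of a bad color with this union as $L$.

\medskip\noindent\textbf{A sphere of polynomials.}
Choose distinct real numbers $z_{c,j}\notin R$, one for each pair $(c,j)$ above. The real polynomials of degree less than $\chi$ form a space of dimension $\chi$, and a nonzero one has fewer than $\chi$ roots. Let $\mathbb S$ be a Euclidean sphere centered at the origin of this space. By compactness, if its radius is large enough, then
\begin{equation}\label{eq:few}
\text{every $p\in\mathbb S$ satisfies $|p|<1$ at fewer than $\chi$ points of $R\cup\{z_{c,j}\}$.}
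\end{equation}
Write $[s]_a^b=\max(a,\min(b,s))$, and define
$$\theta_{c,j}(p)=\bigl[2p(z_{c,j})\bigr]_{-1}^{1}\cdot\prod_{i<j}\bigl[2-2|p(z_{c,i})|\bigr]_0^1 .$$
These functions are continuous and odd in $p$. For each bad $c$, by \eqref{eq:few} there is a first $j\in[\chi]$ with $|p(z_{c,j})|\ge1/2$. For this $j$ we have $|\theta_{c,j}(p)|=1$.

Call $(c,j)$ \emph{active} at $p$ if $\theta_{c,j}(p)\ne0$. This requires $|p(z_{c,i})|<1$ for all $i<j$. So the number of active pairs with color $c$ is at most one more than the number of $i$ with $|p(z_{c,i})|<1$. Summing over $c$ and using \eqref{eq:few},
\begin{equation}\label{eq:active}
\#\{\text{active pairs}\}+\#\{a\in R:|p(a)|<1\}\le2\chi .
\end{equation}

\medskip\noindent\textbf{Inserting the forbidden sets.}
We define $F_p:R\to[-1,1]$. For each pair $(c,j)$, list the labels of $\phi^{-1}(T^+_{c,j}\cup T^-_{c,j})$ in increasing order as $a_1,\dots,a_s$. Let $\sigma_i=\pm1$ according as $\phi(a_i)\in T^\pm_{c,j}$. With $\theta=\theta_{c,j}(p)$ and $\lambda_i=[\,s|\theta|-i+1\,]_0^1$, put
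$$F_p(a_i)=(1-\lambda_i)\,[p(a_i)]_{-1}^{1}+\lambda_i\,\mathrm{sgn}(\theta)\,\sigma_i .$$
For all remaining labels, put $F_p(a)=[p(a)]_{-1}^{1}$. Since $0\le\lambda_i\le s|\theta|$, the function $F_p(a)$ is continuous in $p$. Also $F_{-p}=-F_p$. The sequence $\lambda_1,\dots,\lambda_s$ consists of ones, then at most one value in $(0,1)$, then zeros. It is all zeros for an inactive pair and all ones when $|\theta|=1$.

\begin{claim}\label{cl:F}
For every $p\in\mathbb S$, at most $2\chi$ labels have $|F_p(a)|<1$. The set $S_p=\{a:F_p(a)>0\}$ belongs to $\cI(\phi)$, and its color is good.
\end{claim}
\begin{proof}
If $|F_p(a)|<1$, then either $|p(a)|<1$, or $a$ is the one label of an active pair with $0<\lambda_i<1$. The first assertion therefore follows from \eqref{eq:active}.

The set $\{a:p(a)>0\}$ is a union of at most $\chi$ intervals. For an active pair, the labels with $\lambda_i=1$ lie in at most $4\chi$ fibers. In each fiber they form an interval on which $F_p$ is constant, and at most one further label is modified. So $S_p$ arises from $\{a:p(a)>0\}$ by adding or deleting at most $2\chi(4\chi+1)$ intervals. Each such operation increases the number of intervals by at most one, and $\chi+2\chi(4\chi+1)\le10\chi^2$.

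Finally, let $c$ be bad, and take $j$ with $\theta_{c,j}(p)=\pm1$. Then $F_p=1$ on $\phi^{-1}(T^\pm_{c,j})$, with the same choice of sign. So $S_p$ contains this set and cannot have color $c$.
\end{proof}

For each good color $c$, let $U_c$ be the set of $p\in\mathbb S$ for which there is an $S\in\cI(\phi)$ of color $c$ with $F_p>0$ on $S$ and $F_p<1$ on $R\setminus S$. These sets are open. They cover $\mathbb S$, as we see by taking $S=S_p$. Hence some $U_c$ contains antipodal points $p$ and $-p$. Let $S_1$ and $S_2$ be their witnesses. Then $F_p>0$ on $S_1$ and $F_p<0$ on $S_2$, so the two sets are disjoint. Outside their union we have $-1<F_p<1$, which holds for at most $2\chi$ labels by Claim~\ref{cl:F}.
\end{proof}

\section{The Reduction}\label{sec:three}

Given a Label Cover instance $\Phi$ and an integer $\chi\ge2$, we construct a hypergraph $\cH_0$ with edges of size at most three.

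\medskip\noindent\textbf{Vertices:} Each constraint $e\in E$ has a block $V[e]=\{(e,S):S\in\cI(\phi_e)\}$. The vertex set is the union of the blocks.

\medskip\noindent\textbf{Hyperedges:} Let $e_1,e_2,e_3$ be constraints, not necessarily distinct, with $x_{e_1}=x_{e_2}$ and $y_{e_2}=y_{e_3}$. We add the edge $\{(e_1,S_1),(e_1,S_2),(e_3,S_3)\}$ whenever
$$S_1\cap S_2=\emptyset\qquad\text{and}\qquad \phi_{e_3}^{-1}\Bigl(\phi_{e_2}\bigl(R\setminus(S_1\cup S_2)\bigr)\Bigr)\subseteq S_3 .$$

\begin{lemma}[completeness]\label{lem:comp3}
If $\val(\Phi)=1$, then $\cH_0$ is $2$-colorable.
\end{lemma}
\begin{proof}
Let $A$ satisfy all constraints. Color $(e,S)$ red if $A(x_e)\in S$, and blue otherwise. Consider an edge as above. Its first two vertices are not both red, since $S_1\cap S_2=\emptyset$. If both are blue, then $A(x_{e_2})\in R\setminus(S_1\cup S_2)$. Moreover,
$$\phi_{e_3}(A(x_{e_3}))=A(y_{e_3})=A(y_{e_2})=\phi_{e_2}(A(x_{e_2})).$$
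Thus $A(x_{e_3})\in S_3$, and the third vertex is red.
\end{proof}

\begin{lemma}[soundness]\label{lem:sound3}
If $\cH_0$ is $\chi$-colorable, then $\val(\Phi)\ge1/(8\chi^5)$.
\end{lemma}
\begin{proof}
Fix a $\chi$-coloring. Applying Lemma~\ref{lem:main} to the block $V[e]$ gives a color $c_e$ and sets $B_e\subseteq R$ and $L_e\subseteq R'$. Choose a color $c$ such that $E_c=\{e:c_e=c\}$ has size at least $|E|/\chi$.

For each $x\in X$ incident to $E_c$, fix one constraint $e(x)\in E_c$ at $x$ and put $B(x)=B_{e(x)}$. For each $y\in Y$ incident to $E_c$, fix one constraint $e(y)\in E_c$ at $y$ and put $L(y)=L_{e(y)}$.

Let $e\in E_c$ have endpoints $x$ and $y$. We claim that $\phi_e(B(x))$ meets $L(y)$. Suppose it does not. By the first part of Lemma~\ref{lem:main}, the block of $e(x)$ has disjoint sets $S_1,S_2$ of color $c$ that leave exactly $B(x)$ uncovered. The set $T=\phi_e(B(x))$ has size at most $2\chi$ and avoids $L(y)$. By the second part, the block of $e(y)$ has a set $S_3\supseteq\phi_{e(y)}^{-1}(T)$ of color $c$. These three vertices form a monochromatic edge, with $(e_1,e_2,e_3)=(e(x),e,e(y))$. This contradiction proves the claim.

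In particular, all the lists are nonempty. Label each $x$ uniformly from $B(x)$ and each $y$ uniformly from $L(y)$, independently, and label the other variables arbitrarily. Every constraint in $E_c$ is satisfied with probability at least $1/(2\chi\cdot4\chi^3)$. So the expected fraction of satisfied constraints is at least $1/(8\chi^5)$.
\end{proof}

Let $\cH$ be the $k$-uniform hypergraph obtained from $\cH_0$ by Lemma~\ref{lem:copies} with $b=k\chi$. Both lemmas hold for $\cH$ as well. Its number of vertices satisfies
\begin{equation}\label{eq:size}
N\le k\chi\,|E|\,(|R|+1)^{20\chi^2},
\end{equation}
and for fixed $k$ it can be written down in time polynomial in this bound and the size of $\Phi$.

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:main}:}
We may assume $\eps<1/2$. Put $\alpha=\eps/C_0$, $r=\lceil12/\alpha\rceil$, and $\chi=\lceil(\log n)^{(1-\eps)/2}\rceil$. Let $\Phi$ be the $r$-fold repetition of the instance from Theorem~\ref{thm:mr}. As $r$ is constant, $\Phi$ has $n^{O(1)}$ constraints and $\log|R|=O((\log n)^{\eps})$. If the formula is unsatisfiable, Theorem~\ref{thm:ds} gives
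$$\val(\Phi)\le\bigl(4(\log n)^{-\alpha}\bigr)^{r/4}=O((\log n)^{-3})<\frac1{8\chi^5}$$
for large $n$, and so $\cH$ is not $\chi$-colorable. If the formula is satisfiable, $\cH$ is $2$-colorable. Since $\chi^2\log|R|=O(\log n)$, the bound \eqref{eq:size} is $n^{O(1)}$. Thus the reduction runs in polynomial time, and $\chi\ge(\log N)^{1/2-\eps}$ for large $n$.\qed

\medskip\noindent\textbf{Proof of Theorem~\ref{thm:eth}:}
Use Theorem~\ref{thm:mr} with $\alpha=1/(2C_0)$ and no repetition, and put $\chi=\lceil(\log n)^{\alpha/6}\rceil$. For large $n$ we have $(\log n)^{-\alpha}<1/(8\chi^5)$. Also $\chi^2\log|R|=O((\log n)^{2/3})$, so $N\le n^{1+o(1)}$ and $\chi\ge(\log N)^{\alpha/7}$. An algorithm as in the theorem, with $c=\alpha/7$, would decide 3SAT on formulas of size $n$ in time $2^{O(n^{1-\delta'})}$ for some $\delta'>0$. By the sparsification lemma~\cite{IPZ01}, this contradicts ETH.\qed

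\section{Uniformity Four}\label{sec:four}

We first describe the outer verifier. Let $\T=\mathbb R/\Z$, and let $\|\cdot\|$ denote distance to the nearest integer. Fix a Label Cover instance $\Phi$ and integers $K,M\ge2$. Put $I=[K]\times[M]$ and $I_j=\{j\}\times[M]$.

\begin{definition}
For $j\in[K]$, a \emph{$j$-point} is a tuple $q=(v_i,\xi_i)_{i\in I}$ of variables and \emph{tables}. Here $v_i\in Y$ and $\xi_i\in\T^{R'}$ for $i\in I_j$, while $v_i\in X$ and $\xi_i\in\T^R$ for $i\notin I_j$. The distance between two $j$-points with the same variables is
$$d(q,q')=\sum_{i\in I}\max_a\|\xi_i(a)-\xi'_i(a)\|.$$
It is infinite if their variables differ.

A \emph{line} is a tuple $\tau=(e_i,g_i,h_i)_{i\in I}$ with $e_i\in E$, $g_i\in\T^{R'}$, and $h_i\in\T^R$. Its $j$-point $q_j(\tau)$ has $i$-th entry
$$(y_{e_i},\,g_i)\ \text{ if } i\in I_j,\qquad\bigl(x_{e_i},\ g_i\circ\phi_{e_i}+(j-j')h_i\bigr)\ \text{ if } i\in I_{j'}\text{ with }j'\ne j.$$
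In a \emph{random line}, all the $e_i,g_i,h_i$ are uniform and independent.
\end{definition}

The value of a point under a labeling $A$ is $q[A]=\sum_i\xi_i(A(v_i))$. Clearly $\|q[A]-q'[A]\|\le d(q,q')$. If $A$ satisfies every constraint, then for each line $\tau$ there are $\alpha_\tau,\beta_\tau\in\T$ with
\begin{equation}\label{eq:line}
q_j(\tau)[A]=\alpha_\tau+j\beta_\tau\qquad\text{for all }j\in[K].
\end{equation}
Indeed, $\beta_\tau=\sum_ih_i(A(x_{e_i}))$, and $\alpha_\tau$ collects the remaining terms. So two numbers determine all $K$ values. The next lemma says that when $\val(\Phi)$ is small, Lipschitz functions of the $K$ points obey the tail bound one would expect of independent events.

\begin{lemma}\label{lem:tail}
Let $\Lambda,t\ge1$ and $0<\rho\le1$, and put $\zeta=\rho/(4K^3t\Lambda^2)$. Suppose that
$$|R'|\le\ee^t,\qquad M\ge\frac{6K^4t\Lambda^3}{\rho},\qquad\val(\Phi)\le\frac14\left(\frac{\zeta^2}{Mt\Lambda^2}\right)^4 .$$
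For each $j\in[K]$, let $f_j$ be a $[0,1]$-valued function on $j$-points that is $\Lambda$-Lipschitz with respect to $d$. Assume that for every $i\in I_j$, the average of $f_j$ over the table $\xi_i$, with all else fixed, is at most $\rho$. Then, for a random line $\tau$,
$$\E\exp\Bigl(\sum_{j=1}^Kf_j(q_j(\tau))\Bigr)\le\exp(9\rho K).$$
\end{lemma}

\begin{proof}
Convolving the table entries with a smooth probability kernel preserves the hypotheses, and such convolutions approximate $f_j$ uniformly. So we may assume that each $f_j$ is smooth. We abbreviate $f_j(q_j(\tau))$ to $f_j$.

Fix $j_0\in[K]$ and $\lambda\in[0,1]$, and let
$$\Psi=\exp\Bigl(\lambda\sum_{j\ne j_0}f_j\Bigr),\qquad \E_\nu[\,\cdot\,]=\frac{\E[\,\cdot\;\Psi]}{\E\Psi}.$$
The probability measure $\nu$ has density at most $\ee^K$ with respect to a random line. We will prove
\begin{equation}\label{eq:goal}
\E_\nu f_{j_0}\le3\rho .
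\end{equation}
This suffices. The derivative of $\ln\E\exp(\lambda\sum_jf_j)$ in $\lambda$ is the sum over $j_0$ of
$$\frac{\E[f_{j_0}\ee^{\lambda f_{j_0}}\Psi]}{\E[\ee^{\lambda f_{j_0}}\Psi]}\le\ee\cdot\E_\nu f_{j_0}\le9\rho,$$
and we integrate from $\lambda=0$ to $\lambda=1$.

\medskip\noindent\textbf{Integration by parts.}
Fix $i\in I_{j_0}$ and write $\phi=\phi_{e_i}$. For functions of a $j_0$-point, let $\partial_b$ be the derivative in the entry $\xi_i(b)$. Let $\Delta=\sum_{b\in R'}\partial_b^2$, and let $P_s=\exp(s\Delta)$ be the heat semigroup on this table. The heat kernel of $\T$ at time $t\ge1$ is at most $\sum_{r\in\Z}\exp(-4\pi^2r^2t)\le1+\ee^{-2t}$. Since $|R'|\le\ee^t$, the kernel of $P_t$ is at most $2$. Therefore $P_tf_{j_0}\le2\rho$ everywhere. Put
$$u_i=\int_0^tP_sf_{j_0}\,ds,\qquad\text{so that}\qquad f_{j_0}=P_tf_{j_0}-\Delta u_i\le2\rho-\Delta u_i .$$

For $j\ne j_0$ and $a\in R$, let $D_{i,j,a}$ be the derivative of $f_j$ in the entry $\xi_i(a)$, evaluated at $q_j(\tau)$. The Lipschitz condition for the sup metric bounds the $\ell_1$-norm of a gradient, and $P_s$ preserves this condition. Hence
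\begin{equation}\label{eq:grad}
\sum_{a\in R}|D_{i,j,a}|\le\Lambda,\qquad\sum_{b\in R'}|\partial_bu_i|\le t\Lambda .
\end{equation}
Let $G_a=\lambda\sum_{j\ne j_0}D_{i,j,a}$. The $i$-th table of $q_{j_0}(\tau)$ is $g_i$, and the derivative of $\Psi$ in $g_i(b)$ is $\Psi\sum_{a\in\phi^{-1}(b)}G_a$. Integrating by parts in each $g_i(b)$ gives
\begin{equation}\label{eq:parts}
\E_\nu f_{j_0}\le2\rho+\sum_{a\in R}\E_\nu\bigl[\partial_{\phi(a)}u_i\cdot G_a\bigr].
\end{equation}

Now fix $a$ and all of $\tau$ except the number $s=h_i(a)$. The point $q_{j_0}(\tau)$ does not depend on $s$, so neither does $\partial_{\phi(a)}u_i$. For $j\neq j_0$ we have $\frac{d}{ds}f_j=(j-j_0)D_{i,j,a}$. Thus $\int_\T G_a\,ds=0$ and $\Psi'/\Psi=\lambda\sum_{j\ne j_0}(j-j_0)D_{i,j,a}$. By Cauchy--Schwarz,
$$G_a^2\le K\sum_{j\ne j_0}D_{i,j,a}^2,\qquad(\Psi'/\Psi)^2\le K^3\sum_{j\ne j_0}D_{i,j,a}^2 .$$
Proposition~\ref{prop:circle} in the appendix now gives
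$$\Bigl|\int_\T G_a\Psi\,ds\Bigr|\le K^2\int_\T\Psi\sum_{j\ne j_0}D_{i,j,a}^2\,ds .$$
Substituting into \eqref{eq:parts}, we obtain, for every $i\in I_{j_0}$,
\begin{equation}\label{eq:xi}
\E_\nu f_{j_0}\le2\rho+K^2\sum_{j\ne j_0}\E_\nu\Xi_{i,j},\qquad\text{where}\quad\Xi_{i,j}=\sum_{a\in R}|\partial_{\phi_{e_i}(a)}u_i|\,D_{i,j,a}^2 .
\end{equation}

\medskip\noindent\textbf{Decoding.}
Fix $j\ne j_0$. For $i\in I_{j_0}$, define
$$\mathcal A_i=\{a:|D_{i,j,a}|\ge\zeta\},\qquad\mathcal B_i=\{b:|\partial_bu_i|\ge\zeta\}.$$
The first list is determined by $q_j(\tau)$ and the second by $q_{j_0}(\tau)$. By \eqref{eq:grad}, their sizes are at most $\Lambda/\zeta$ and $t\Lambda/\zeta$. Call $i$ \emph{matched} if $\phi_{e_i}(\mathcal A_i)$ meets $\mathcal B_i$, and let $Z$ be the number of matched $i\in I_{j_0}$.

\begin{claim}\label{cl:matched}
$\E_\nu Z\le3K$.
\end{claim}
\begin{proof}
Let $J\subseteq I_{j_0}$, and consider a random line, without the tilt. For $i\in J$, the table $\xi_i=g_i\circ\phi_{e_i}+(j-j_0)h_i$ of $q_j(\tau)$ is uniform and independent of $(e_i,g_i)$, because $j-j_0$ is a nonzero integer. Condition on all data with index outside $J$, and on $g_i$ and $\xi_i$ for $i\in J$. The constraints $(e_i)_{i\in J}$ remain uniform and independent. The point $q_j(\tau)$ is now a function of $(x_{e_i})_{i\in J}$, and $q_{j_0}(\tau)$ is a function of $(y_{e_i})_{i\in J}$. Choosing a random element of each nonempty list therefore gives a randomized labeling of $\Phi^{\otimes|J|}$. By Theorem~\ref{thm:ds},
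$$\Pr[\text{all }i\in J\text{ are matched}]\le\Bigl(\frac{t\Lambda^2}{\zeta^2}\,(4\val(\Phi))^{1/4}\Bigr)^{|J|}\le M^{-|J|}.$$
Summing over $J$ gives $\E2^Z\le(1+1/M)^M\le\ee$. By Jensen's inequality, $2^{\E_\nu Z}\le\E_\nu2^Z\le\ee^{K+1}$, which proves the claim.
\end{proof}

By \eqref{eq:grad}, we always have $\Xi_{i,j}\le t\Lambda^3$. If $i$ is not matched, then every $a$ has $|D_{i,j,a}|<\zeta$ or $|\partial_{\phi_{e_i}(a)}u_i|<\zeta$, and so $\Xi_{i,j}\le2t\Lambda^2\zeta$. Averaging \eqref{eq:xi} over the $M$ indices $i\in I_{j_0}$ yields
$$\E_\nu f_{j_0}\le2\rho+K^3\Bigl(\frac{3K\,t\Lambda^3}{M}+2t\Lambda^2\zeta\Bigr)\le3\rho .$$
This is \eqref{eq:goal}.
\end{proof}

\subsection{The $4$-uniform reduction}

Let $\ell=\lceil\log n\rceil$, which we assume is large, and set
$$K=\ell^3,\quad m=\ell^4,\quad M=\ell^{40},\quad\Lambda=4m^2,\quad\rho=22\,\ell^{-3/2},\quad t=\ell,\quad Q=\Lambda K^3M .$$
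Let $\gamma=\ell^{-O(1)}$ be small enough for the bound on $\val(\Phi)$ in Lemma~\ref{lem:tail}, and take $\Phi$ from Theorem~\ref{thm:raz} with soundness $\gamma$. Its alphabets have size $\ell^{O(1)}$, so the conditions on $|R'|$ and $M$ in that lemma also hold.

A \emph{grid line} is a line whose tables $g_i,h_i$ take values in $\frac1Q\Z/\Z$. Define
$$\Omega=\bigl(\tfrac1{mK}\Z/\Z\bigr)^2,\qquad\pi_j:\Omega\to\Z_m,\qquad\pi_j(\alpha,\beta)=\lfloor m(\alpha+j\beta)\rfloor .$$
For $S_1,S_2\subseteq\Omega$, let $\Ag(S_1,S_2)$ be the set of elements that lie in both or in neither. For $s\in\Z_m^I$, let $q+s$ be the point obtained from $q$ by adding the constant $s_i/m$ to the $i$-th table, for each $i$. Write $|s|=\sum_is_i\in\Z_m$. Then $(q+s)[A]=q[A]+|s|/m$. We define a hypergraph $\cH_0$ as follows.

\medskip\noindent\textbf{Vertices:} The vertices are the pairs $(\tau,S)$, where $\tau$ is a grid line and $S\subseteq\Omega$.

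\medskip\noindent\textbf{Hyperedges:} Suppose grid lines $\tau,\tau'$, an index $j$, and a shift $s\in\Z_m^I$ satisfy
$$d\bigl(q_j(\tau),\,q_j(\tau')+s\bigr)\le1/m .$$
We add the edge $\{(\tau,S_1),(\tau,S_2),(\tau',S_3),(\tau',S_4)\}$ whenever every element of $\pi_j(\Ag(S_1,S_2))$ is at cyclic distance more than $7$ from every element of $\pi_j(\Ag(S_3,S_4))+|s|$.

\begin{lemma}[completeness]\label{lem:comp4}
If $\val(\Phi)=1$, then $\cH_0$ is $2$-colorable.
\end{lemma}
\begin{proof}
Let $A$ satisfy all constraints. Round the pair $(\alpha_\tau,\beta_\tau)$ of \eqref{eq:line} down to $\omega_\tau\in\Omega$. Then $\|\pi_j(\omega_\tau)/m-q_j(\tau)[A]\|\le3/m$ for every $j$. Color $(\tau,S)$ red if $\omega_\tau\in S$, and blue otherwise. For an edge as above, $\pi_j(\omega_\tau)$ and $\pi_j(\omega_{\tau'})+|s|$ are at distance at most $3+1+3=7$. Hence $\omega_\tau\notin\Ag(S_1,S_2)$ or $\omega_{\tau'}\notin\Ag(S_3,S_4)$. So one of the two pairs receives both colors.
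\end{proof}

\begin{lemma}[soundness]\label{lem:sound4}
If $\val(\Phi)\le\gamma$, then every independent set of $\cH_0$ has density less than $2\ee^{-\ell}$.
\end{lemma}
\begin{proof}
Suppose $W$ is an independent set of density at least $2\ee^{-\ell}$, and let $W_\tau=\{S:(\tau,S)\in W\}$. Call $\tau$ \emph{heavy} if $W_\tau$ has density at least $\ee^{-\ell}$ among the subsets of $\Omega$. At least an $\ee^{-\ell}$ fraction of the grid lines are heavy.

Let $\tau'$ be heavy and $j\in[K]$. View a subset of $\Omega$ as the tuple of its intersections with the $m$ fibers of $\pi_j$. Apply Lemma~\ref{lem:conc} to $W_{\tau'}$ and the family of complements of its members. This gives $S_3,S_4\in W_{\tau'}$ with $|\pi_j(\Ag(S_3,S_4))|\le\sqrt{2m\ell}$. Fix such a pair, and let $\cL_j(\tau')\subseteq\Z_m$ consist of the elements within distance $7$ of $\pi_j(\Ag(S_3,S_4))$. Then $|\cL_j(\tau')|\le15\sqrt{2m\ell}\le\rho m$.

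We next turn these lists into Lipschitz functions. Below, $\cL$ ranges over the subsets of $\Z_m$ of size at most $\rho m$. For a $j$-point $q$, let $d_{j,\cL}(q)$ be the minimum of $1$ and all the distances $d(q,q_j(\tau')+s)$ for which $\tau'$ is heavy and $\cL_j(\tau')+|s|=\cL$. For $\omega\in\Omega$, define
$$w_{j,\cL}(q)=\frac{\exp(-2m^2d_{j,\cL}(q))}{\sum_{\cL'}\exp(-2m^2d_{j,\cL'}(q))},\qquad f_{j,\omega}(q)=\sum_{\cL\ni\pi_j(\omega)}w_{j,\cL}(q).$$

\begin{claim}\label{cl:hyp}
For each $\omega$, the functions $f_{1,\omega},\dots,f_{K,\omega}$ satisfy the hypotheses of Lemma~\ref{lem:tail}.
\end{claim}
\begin{proof}
They take values in $[0,1]$. Each $d_{j,\cL}$ is $1$-Lipschitz, so $f_{j,\omega}(q')\ge\exp(-4m^2d(q,q'))f_{j,\omega}(q)$. It follows that $f_{j,\omega}$ is $\Lambda$-Lipschitz.

By definition, $w_{j,\cL+|s|}(q+s)=w_{j,\cL}(q)$ for every $s\in\Z_m^I$. Let $s$ have a uniformly random entry at an index $i$ and zeros elsewhere. Then
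$$\E_sf_{j,\omega}(q+s)=\sum_{\cL}w_{j,\cL}(q)\,\Pr_s\bigl[\pi_j(\omega)\in\cL+|s|\bigr]\le\rho .$$
Averaging this over the table $\xi_i$ gives the remaining hypothesis.
\end{proof}

\begin{claim}\label{cl:heavy}
For every heavy $\tau$ there is an $\omega\in\Omega$ with $\sum_jf_{j,\omega}(q_j(\tau))\ge\ell^2/3$.
\end{claim}
\begin{proof}
Choose $j\in[K]$ uniformly, choose $\cL$ with probability $w_{j,\cL}(q_j(\tau))$, and put $U=\pi_j^{-1}(\cL)$. The list $\cL_j(\tau)$ has $d_{j,\cL_j(\tau)}(q_j(\tau))=0$. Hence the lists with $d_{j,\cL}(q_j(\tau))>1/m$ have total probability at most $2^m\ee^{-2m}\le1/2$.

Suppose $d_{j,\cL}(q_j(\tau))\le1/m$, and let $\tau'$ and $s$ attain this distance. No two sets $S_1,S_2\in W_\tau$ are complementary on $U$. Otherwise $\pi_j(\Ag(S_1,S_2))$ would avoid $\cL=\cL_j(\tau')+|s|$, and together with the pair defining $\cL_j(\tau')$ they would form an edge inside $W$. Let $S$ be uniform in $W_\tau$. Then $S\cap U$ takes at most half of its $2^{|U|}$ possible values, and so $|U|-\Ent(S\cap U)\ge1$.

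Since $\tau$ is heavy, $|\Omega|-\Ent(S)\le\ell/\ln2\le3\ell/2$. By Lemma~\ref{lem:shearer}, some $\omega$ has $\Pr[\omega\in U]\ge1/(3\ell)$. This probability equals $\frac1K\sum_jf_{j,\omega}(q_j(\tau))$, and $K=\ell^3$.
\end{proof}

By Claim~\ref{cl:heavy}, a single $\omega$ works for at least an $\ee^{-\ell}/|\Omega|$ fraction of the grid lines. Rounding the tables of a random line down produces a uniform grid line. This moves each of its points by at most $K^2M/Q$, and so changes $\sum_jf_{j,\omega}$ by at most $\Lambda K^3M/Q=1$. Claim~\ref{cl:hyp} and Lemma~\ref{lem:tail} now give
$$\frac{\ee^{-\ell}}{|\Omega|}\exp\Bigl(\frac{\ell^2}{3}-1\Bigr)\le\exp(9\rho K)=\exp\bigl(198\,\ell^{3/2}\bigr).$$
As $|\Omega|=\ell^{14}$, this is false for large $\ell$.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{thm:four}:}
Apply Lemma~\ref{lem:copies} to $\cH_0$ with $k=4$ and $b=4\cdot3^\ell$, obtaining a $4$-uniform hypergraph $\cH$. If the formula is satisfiable, $\cH$ is $2$-colorable by Lemma~\ref{lem:comp4}. Otherwise, by Lemma~\ref{lem:sound4}, its independent sets have density less than $2\ee^{-\ell}+3^{-\ell}\le2^{-\ell}$. The number of vertices is
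$$N=b\cdot2^{|\Omega|}\cdot\bigl(|E|\,Q^{|R|+|R'|}\bigr)^{KM}\le2^{\ell^C}$$
for an absolute constant $C$. The edges can be listed in time $2^{\ell^{O(1)}}$ by trying all quadruples of vertices, all $j$, and all $m^{KM}$ shifts. The reduction is therefore deterministic and quasi-polynomial. Since $2^{-\ell}\le2^{-(\log N)^{1/C}}$, the theorem holds with $c=1/C$.\qed

\appendix
\section{An Inequality on the Circle}

This is the estimate used in the proof of Lemma~\ref{lem:tail}. All integrals are over $\T$, which has total length one.

\begin{proposition}\label{prop:circle}
Let $G,\Psi:\T\to\mathbb R$ be smooth, with $\Psi>0$ and $\int G=0$. Then
$$\Bigl|\int G\Psi\Bigr|\le\Bigl(\int G^2\Psi\Bigr)^{1/2}\Bigl(\int(\Psi'/\Psi)^2\,\Psi\Bigr)^{1/2}.$$
\end{proposition}
\begin{proof}
Let $\Psi_0=\min\Psi$, and let $F$ be the second factor on the right. At every point,
$$\sqrt\Psi-\sqrt{\Psi_0}\le\int\bigl|(\sqrt\Psi)'\bigr|=\frac12\int\frac{|\Psi'|}{\sqrt\Psi}\le\frac F2 .$$
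Hence $0\le\Psi-\Psi_0\le2\sqrt\Psi\,(\sqrt\Psi-\sqrt{\Psi_0})\le F\sqrt\Psi$. Since $\int G=0$,
$$\Bigl|\int G\Psi\Bigr|=\Bigl|\int G\,(\Psi-\Psi_0)\Bigr|\le F\int|G|\sqrt\Psi\le F\Bigl(\int G^2\Psi\Bigr)^{1/2}.\qedhere$$
\end{proof}

\end{document}
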